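\documentclass[11pt,reqno,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\KL}{KL}

\title[Sampling $(\Delta+2)$-colorings in almost linear time]{Sampling $(\Delta+2)$-Colorings in Almost Linear Time:\\ Sparse Queries and Vertex Deletion}
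\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Glauber dynamics on the $k$-colorings of an $n$-vertex graph of maximum degree $\Delta$ was recently shown to mix in polynomial time whenever $k\ge\Delta+2$. At this threshold the available bounds are either quadratic in $n$ or at least exponential in $\Delta$. Bounds of order $n\log n$ for growing $\Delta$ have required $k\ge(1+\delta)\Delta$.

We prove that for every $k\ge\Delta+2$ the mixing time is $\exp((\log\Delta)^{O(1)})\,n\log n$ on all graphs without near-cliques. Our only assumption is that no neighborhood spans more than $(1-1/\mathrm{polylog}\,k)\,k^2/2$ edges.

The proof establishes a log-Sobolev inequality and has two main ingredients. The first, valid on every graph, bounds the information contained in a sparse family of local queries to a random coloring. The second deletes a vertex from a random coloring, keeps the rest exactly uniform, and gives the neighbors of that vertex an extra spare color.
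\end{abstract}

\maketitle

\section{Introduction}

How long does it take to generate a random proper coloring of a graph by recoloring one vertex at a time? Let $G=(V,E)$ have $n$ vertices and maximum degree $\Delta$. Let $\Omega$ be the set of its proper colorings with colors from $[k]=\{1,\dots,k\}$, where $k\ge3$.

\begin{definition}[Glauber dynamics]
A step of the \emph{Metropolis} dynamics picks a uniform vertex $v$ and a uniform color $c$, and gives $v$ the color $c$ unless a neighbor of $v$ has it. A step of the \emph{heat-bath} dynamics picks a uniform vertex and gives it a uniform color among those absent from its neighborhood.
\end{definition}

For $k\ge\Delta+2$ both chains converge to the uniform distribution on $\Omega$. The mixing time $\Tmix(\eps)$ is the number of steps needed, from the worst start, to come within total variation distance $\eps$ of it. Order $n\log n$ steps are necessary on bounded-degree graphs \cite{HS}.

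Jerrum \cite{Jer} showed that $O(n\log n)$ steps suffice when $k\ge(2+\delta)\Delta$. The ratio $k/\Delta$ needed for polynomial mixing was lowered in \cite{Vig,CDMPP,CV,LO,Yang}. A second line of work \cite{DF,HV} trades girth for colors. Jain, Mizgerd and Vigoda \cite{JMV} obtained $O_\delta(n\log n)$ mixing for $k\ge(1+\delta)\Delta$ on graphs of girth at least $7$ and large degree, and Chen and Liu \cite{CL} proved rapid mixing in this range at girth $5$.

Two recent papers apply to all graphs. Boban, Chen, Feng, Guo, Liu, Liu, Yang and Zhang \cite{Bob} proved $O_\delta(n\log n)$ mixing for $k\ge(1+\delta)\Delta$ and $\Delta\ge\Delta_0(\delta)$. Mizgerd \cite{Miz} proved Jerrum's conjecture that $k\ge\Delta+2$ suffices for polynomial mixing, with the bound $\Delta^{O(1)}n^2$; he also reports an independent proof of the conjecture by Shao and Shi. In addition, he constructed bipartite graphs with mixing time $\Omega(nk/(k-\Delta))$. So some dependence on $\Delta$ is unavoidable at the threshold.

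This leaves the question of whether the mixing time stays close to linear in $n$ down to $\Delta+2$ colors. For constant $\Delta$ one can combine the method of \cite{Miz} with the theorem of Chen, Liu and Vigoda \cite{CLV}, but at $k=\Delta+2$ the resulting constant is at least exponential in $\Delta$. We obtain a quasi-polynomial constant for all graphs without near-cliques.

\begin{theorem}\label{thm:main}
For every $A\ge1$ there is a constant $C$ such that the following holds. Let $k\ge\Delta+2$, and suppose that every vertex of $G$ lies in at most
\begin{equation}\label{eq:hyp}
\bigl(1-(\log_2k)^{-A}\bigr)\,k^2/2
\end{equation}
triangles. Then for $0<\eps\le1/2$ the Metropolis and heat-bath dynamics both satisfy
\[
\Tmix(\eps)\le\exp\bigl(C(\log k)^C\bigr)\,n\log(n/\eps).
\]
\end{theorem}

Jerrum's bound covers $k>3\Delta$, so $\log k$ may be replaced by $\log\Delta$ in the conclusion. In particular, the mixing time is $n^{1+o(1)}$ for degrees up to $\exp((\log n)^c)$, for some $c=c(A)>0$. The hypothesis holds for triangle-free graphs, including the examples behind Mizgerd's lower bound. It also holds when every edge lies in at most $0.99\Delta$ triangles, and for edge colorings of simple graphs of maximum degree $D$ with $2D$ colors.

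\begin{remark}
One may expect $\Tmix=O(\frac{k}{k-\Delta}\,n\log n)$ on every graph. Theorem~\ref{thm:main} falls short of this in two ways. It excludes graphs in which some neighborhood is almost a clique of size almost $k$. Its dependence on $\Delta$ is also not polynomial, so the bound of \cite{Miz} remains better when $\Delta$ is a power of $n$.
\end{remark}

\subsection{Technical Overview}

Write $\Ent f=\E f\log f-\E f\log\E f$. We bound the entropy of a function $f\ge0$ on $\Omega$ by gradually revealing information about a uniform coloring $\sigma$. At all times the unrevealed vertices carry a uniform list coloring. The \emph{slack} of a vertex is the size of its list minus its degree.

When all slacks are at least $s$, revealing the colors of a $\theta$ fraction of the vertices may shrink the conditional entropy by a factor of about $\exp(\theta k/s)$. Revealing a color need not increase any slack, since each neighbor loses both an edge and a color. Starting from $s=2$, the total loss is therefore exponential in $k$. We avoid this by first making the slack grow.

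\medskip
\noindent\textbf{Stage I: Creating slack.}
The number of colors available at $v$ equals its slack plus the number of color repetitions among its neighbors. We may therefore forget the color of $v$ and reveal a random repetition in its place. The remaining coloring is exactly uniform for new lists. Each neighbor of $v$ loses an edge, and it pays for this with a color with probability at most $1/3$. Deleting about an $s/k$ fraction of the vertices thus doubles the slack. After $O(\log k)$ doublings the slack is $k/\mathrm{polylog}\,k$.

A repetition can be found by asking where a few random colors occur in the neighborhood of $v$. To control the cost of a doubling we bound the information contained in such queries. Here is the simplest case of the bound; the general statement is Theorem~\ref{thm:query}. We write $h^2(\nu,\mu)=\sum_x(\sqrt{\nu(x)}-\sqrt{\mu(x)})^2$.

\begin{theorem}\label{thm:simple}
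Let $G$ be any graph, let $k\ge\Delta+2$, and let $\mu$ be uniform on $\Omega$. The one-vertex marginals of every distribution $\nu$ on $\Omega$ satisfy
\[
\sum_{v\in V}h^2(\nu_v,\mu_v)\le\frac{48k}{k-\Delta}\KL(\nu\|\mu).
\]
\end{theorem}

A few queries suffice only if repetitions are plentiful. This is a local uniformity property, and its proof is the only place where \eqref{eq:hyp} is used.

\medskip
\noindent\textbf{Stage II: Revealing the colors.}
Once the slack is large we can afford to reveal almost all colors. The vertices that remain form clusters around places where Stage I failed. Some failures are caused by an atypical $\sigma$, and $f$ may be concentrated on exactly such colorings. We charge these clusters to the Dirichlet form by resampling their atypical parts one at a time.

\subsection{Comparison with previous work}

\emph{The tree dynamics.} Our main external input is Mizgerd's three-color inequality \cite[Proposition~2.4]{Miz}. Lemmas~\ref{lem:bochner} and~\ref{lem:poincare} are list versions of his consequences of it, with the same proofs. Our contribution in Section~\ref{sec:queries} is to show that his Poincar\'e inequality survives a family of nonlinear tilts. We represent a tilt by hidden variables and compare the conditional generators with their average. A related comparison of generators appears in the extended Bochner method of \cite{Bob}.

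\emph{Localization.} Tracking entropy along a revealing process is the framework of Chen and Eldan \cite{CE}, and Theorem~\ref{thm:simple} is a Hellinger form of entropic independence \cite{AJKPV}. The entropy argument of \cite{Bob} also follows this framework, with slack linear in $k$ from the start. Stage I is what allows us to start from slack $2$.

\emph{Local uniformity.} Lower bounds on the number of available colors go back to \cite{DF} and are central in \cite{Hay,JMV}. Mizgerd \cite[Theorem~4.1]{Miz} bounds their expected number in terms of the non-edges in a neighborhood. We need a tail bound that tolerates lists and boundary conditions, and we prove one by a switching argument.

\subsection{Notation}

An \emph{instance} is a graph $H$ with lists $L_u\subseteq[k]$ such that every slack $s_u=|L_u|-d_u$ is at least $2$, where $d_u$ is the degree in $H$. Its vertices are called \emph{free}, and $\mu$ denotes the uniform distribution on its proper list colorings. We write $A_v=L_v\setminus\sigma(N(v))$ for the set of available colors, so that $|A_v|\ge s_v$. To \emph{pin} a vertex is to reveal its color, remove the vertex, and remove that color from the lists of its neighbors. This decreases no slack. Single-vertex recolorings connect all colorings of an instance: fix the vertices in turn, first moving their neighbors off the target color.

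For a vertex set $B$, let $P_B$ be conditional expectation given the colors outside $B$. Put
\[
\cE_B(u)=\E(u-P_Bu)^2,\qquad \cE(u)=\sum_v\cE_v(u),\qquad \Ent_Bf=\Ent f-\Ent P_Bf .
\]
We use $h^2$ for arbitrary nonnegative measures. It is homogeneous and subadditive, and $h$ is a metric. Hence a nonnegative kernel $\mathsf p$ with row sums at most $\Lambda$ satisfies
\begin{equation}\label{eq:dp}
h^2(\nu\mathsf p,\mu\mathsf p)\le\Lambda h^2(\nu,\mu).
\end{equation}
We also use two standard inequalities, in which $\mu_{\min}$ is the least positive mass of $\mu$:
\begin{equation}\label{eq:std}
\KL(\nu\|\mu)\le\Bigl(2+\log\frac1{\mu_{\min}}\Bigr)h^2(\nu,\mu),
\qquad
\E\bigl(\sqrt f-\sqrt{P_Bf}\bigr)^2\le2\cE_B(\sqrt f).
\end{equation}
Distances and balls $B_r(\cdot)$ always refer to $G$.

\subsection{Outline of Paper}

Section~\ref{sec:queries} proves the query inequality, and Section~\ref{sec:lu} proves local uniformity. Section~\ref{sec:delete} defines vertex deletion and bounds its cost. Section~\ref{sec:clusters} treats the exceptional clusters. Section~\ref{sec:main} combines these results to prove Theorem~\ref{thm:main}.

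\section{Information in sparse queries}\label{sec:queries}

The results of this section need no assumption on the graph.

\subsection{The tree dynamics}

Consider a graph with lists in $[k]$ that has at least one coloring. For now the slacks may have any sign. For a pair of colors $\alpha$, an \emph{$\alpha$-tree} of $\sigma$ is a component $T$ of the subgraph induced by $\sigma^{-1}(\alpha)$ that is a tree and has $\alpha\subseteq L_u$ for all $u\in T$. Exchanging the two colors on $T$ gives another coloring $\sigma^T$. The colorings reached from $\sigma$ by such flips form a Boolean cube, the \emph{$\alpha$-cube}. On it we write $f=\sum_F\hat f(F)\chi_F$, where $F$ ranges over sets of $\alpha$-trees.

Give the vertices positive masses, and let $m(T)$ be the total mass of $T$. For $F\ne\emptyset$, let $T(F)$ be a tree of least mass in $F$, with ties broken by a fixed order on vertex sets. Define
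\[
\cL_\alpha\chi_\emptyset=0,\qquad \cL_\alpha\chi_F=\frac{\chi_F}{m(T(F))},\qquad \cL=\sum_\alpha\cL_\alpha,\qquad
e_\alpha(T)=\frac1{m(T)^2}\sum_{F:\,T(F)=T}\hat f(F)^2 .
\]
Each $\cL_\alpha$ is positive semidefinite. By Parseval's identity,
\[
\E(\cL_\alpha f)^2=\E\sum_Te_\alpha(T),\qquad \E[f\cL f]=\E\sum_{\alpha,T}m(T)e_\alpha(T).
\]

\begin{lemma}[after Mizgerd \cite{Miz}]\label{lem:bochner}
For all lists, positive masses and functions $f$,
\[
\E(\cL f)^2\ge\frac12\,\E\sum_{\alpha,T}e_\alpha(T)\sum_{u\in T}(|L_u|-d_u).
\]
\end{lemma}

\begin{proof}
Proposition~2.4 of \cite{Miz} states the following. Take the uniform $3$-coloring of any $3$-colorable graph, any positive masses, and any set of marked vertices, and define $\cL$ and $e_\alpha$ using only trees without marked vertices. Then
\[
\E(\cL f)^2\ge\frac12\,\E\sum_{\alpha,T}e_\alpha(T)\sum_{u\in T}(3-d_u).
\]
(There, ties are broken so as to maximize the innermost sum, so any other rule is also valid.) To include lists, add a marked triangle $t_1t_2t_3$, join $u$ to $t_c$ whenever $c\notin L_u$, and let $f$ vanish unless each $t_c$ has color $c$. This proves the lemma for $k=3$.

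For general $k$ and a triple of colors $\Gamma$, put $\cL_\Gamma=\sum_{\alpha\subset\Gamma}\cL_\alpha$. Operators belonging to disjoint pairs commute, so their products are positive semidefinite. Hence
\[
\E(\cL f)^2\ge\sum_\Gamma\E(\cL_\Gamma f)^2-(k-3)\sum_\alpha\E(\cL_\alpha f)^2 .
\]
Apply the case $k=3$ after conditioning on $\sigma^{-1}(\Gamma)$ and on the colors elsewhere. Let $n_c(u)$ be the number of neighbors of $u$ with color $c$. Since $T$ has $|T|-1$ edges, the triple $\alpha\cup\{c\}$ gives $e_\alpha(T)$ the coefficient
\[
1+\frac12\sum_{u\in T}\bigl(\one\{c\in L_u\}-n_c(u)\bigr).
\]
The sum of these coefficients over $c\notin\alpha$ is $k-3+\frac12\sum_{u\in T}(|L_u|-d_u)$.
\end{proof}

\subsection{Stability under tilts}

From now on we work in an instance and use the slacks as masses, so that $m(T)=\sum_{u\in T}s_u$.

\begin{definition}
A \emph{query} is a pair $Q=(S,C)$ of a vertex set and a color set. Its \emph{answer} on $\sigma$ is $(S\cap\sigma^{-1}(c))_{c\in C}$. Weights $w_Q\ge0$ are \emph{sparse} if, for some $r\ge1$, they are supported on queries with $|C|\le r$ and
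\begin{equation}\label{eq:sparse}
\sum_{Q:\,u\in S,\ c\in C}w_Q\le\frac{s_u}{16rk}\qquad\text{for all }u\text{ and }c.
\end{equation}
\end{definition}

Say that $Q$ \emph{blocks} an $\alpha$-tree $T$ if $S$ meets $T$ and $C$ meets $\alpha$. This happens exactly when flipping $T$ changes the answer. By \eqref{eq:sparse},
\begin{equation}\label{eq:block}
\sum_{Q\text{ blocks }T}w_Q\le\frac{m(T)}{8rk}.
\end{equation}

\begin{proposition}\label{prop:tilt}
Let $(w_Q)$ be sparse. For each $Q$, let $\psi_Q$ and $\phi_Q$ be functions of its answer, with $0\le\psi_Q\le1$. If $\pi\propto\mu\exp(\sum_Qw_Q\psi_Q)$, then
\[
\Var_\pi\Bigl(\sum_Qw_Q\phi_Q\Bigr)\le\frac38\sum_Qw_Q\Var_\pi\phi_Q .
\]
\end{proposition}

\begin{proof}
Draw $\sigma\sim\pi$. Given $\sigma$, put each $Q$ in a random set $\xi$ independently with probability $1-e^{-w_Q\psi_Q}\le w_Q$. The joint law is proportional to $\mu(\sigma)\prod_{Q\in\xi}(e^{w_Q\psi_Q}-1)$. So, given $\xi$ and the answers to its queries, $\sigma$ is a uniform coloring from reduced lists. Namely, a vertex found to have color $c$ gets the list $\{c\}$, and a vertex found not to have color $c$ loses it. The trees for the reduced lists are the original trees not blocked by $\xi$.

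Let $\cL^\xi$ and $e^\xi_\alpha$ refer to the reduced lists and the original masses. For a function $f$ put
\[
\bar\cL f(\sigma)=\E[\cL^\xi f(\sigma)\mid\sigma],\qquad
\cD(f)=\E_\pi[f\bar\cL f]=\E\sum_{\alpha,T}m(T)e_\alpha^\xi(T).
\]
The operator $\bar\cL$ is self-adjoint and positive semidefinite on $L^2(\pi)$. Its kernel consists of the constants, because $\xi=\emptyset$ has positive probability and single-vertex recolorings are tree flips. We show that its spectral gap is at least $1/3$.

\medskip
\noindent\textbf{Step 1: little slack is lost.}
The total slack of an unblocked tree $T$ for the reduced lists is at least $m(T)-\sum_{Q\in\xi}|S\cap T||C|$. A query contributes to this sum only if $C\cap\alpha=\emptyset$. In that case $e_\alpha^\xi$ does not depend on whether $Q\in\xi$. By conditional independence and \eqref{eq:sparse},
\[
\E\sum_{\alpha,T}e^\xi_\alpha(T)\sum_{Q\in\xi}|S\cap T||C|
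\le\E\sum_{\alpha,T}e^\xi_\alpha(T)\sum_Qw_Q|S\cap T||C|\le\frac{\cD(f)}{16}.
\]
Lemma~\ref{lem:bochner} now gives $\E(\cL^\xi f)^2\ge\frac{15}{32}\cD(f)$.

\medskip
\noindent\textbf{Step 2: the generator fluctuates little.}
The Efron--Stein inequality, applied given $\sigma$, yields
\[
\E(\cL^\xi f-\bar\cL f)^2\le\sum_Qw_Q\,\E\bigl[\one\{Q\notin\xi\}(\cL^{\xi\cup\{Q\}}f-\cL^\xi f)^2\bigr].
\]
Fix $\xi$ and an $\alpha$-cube for the reduced lists. On this cube $\cL_\alpha^{\xi\cup\{Q\}}-\cL_\alpha^\xi$ is a Fourier multiplier. It vanishes on $\chi_F$ unless $Q$ blocks $T(F)$, and then its absolute value is at most $1/m(T(F))$. So its value on $f$ has mean square at most the sum of $e_\alpha^\xi(T)$ over the trees blocked by $Q$. At most $rk$ pairs $\alpha$ meet $C$. By Cauchy--Schwarz and \eqref{eq:block},
\[
\E(\cL^\xi f-\bar\cL f)^2\le rk\,\E\sum_{\alpha,T}e^\xi_\alpha(T)\sum_{Q\text{ blocks }T}w_Q\le\frac{\cD(f)}8 .
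\]
Subtracting, $\E_\pi(\bar\cL f)^2\ge\frac{11}{32}\cD(f)\ge\frac13\cD(f)$ for every $f$. Thus every nonzero eigenvalue of $\bar\cL$ is at least $1/3$, and
\begin{equation}\label{eq:treeP}
\Var_\pi f\le3\cD(f).
\end{equation}

\medskip
\noindent\textbf{Step 3: sums of query functions.}
Let $f=\sum_Qw_Q\phi_Q$ and $F\ne\emptyset$. The coefficient $\hat\phi_Q(F)$ vanishes unless $Q$ blocks $T(F)$. Therefore Cauchy--Schwarz and \eqref{eq:block} give
\[
\frac{\hat f(F)^2}{m(T(F))}\le\frac1{8rk}\sum_Qw_Q\hat\phi_Q(F)^2 .
\]
For each $\alpha$, the quantity $\E\sum_{F\ne\emptyset}\hat\phi_Q(F)^2$ is an expected conditional variance, so it is at most $\Var_\pi\phi_Q$. It is nonzero for at most $rk$ pairs $\alpha$. Hence $\cD(f)\le\frac18\sum_Qw_Q\Var_\pi\phi_Q$, and \eqref{eq:treeP} completes the proof.
\end{proof}

\subsection{The query inequality}

Write $\nu_Q$ for the law of the answer to $Q$ under $\nu$.

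\begin{theorem}\label{thm:query}
In every instance, for all sparse weights and all distributions $\nu$ on the colorings,
\[
\sum_Qw_Q\,h^2(\nu_Q,\mu_Q)\le3\KL(\nu\|\mu).
\]
\end{theorem}

\begin{proof}
Set $\phi_Q=\frac12(\nu_Q-\mu_Q)/(\nu_Q+\mu_Q)$, a function of the answer with values in $[-\frac12,\frac12]$. Let $\Phi=\sum_Qw_Q\phi_Q$ and $\Psi=\sum_Qw_Q\phi_Q^2$. For $0\le t\le1$, the measure proportional to $e^{t\Phi}\mu$ is covered by Proposition~\ref{prop:tilt}, with $\psi_Q=t(\phi_Q+\frac12)$. Under this measure $\Var_t\Phi$ and $\Var_t\Psi$ are both at most $\frac38\E_t\Psi$. Thus
\[
\frac d{dt}\E_t\Psi=\Cov_t(\Phi,\Psi)\le\frac38\E_t\Psi,
\]
and so $\Var_t\Phi\le\frac38e^{3/8}\E_\mu\Psi$. The variational formula for relative entropy gives
\[
\E_\nu\Phi-\E_\mu\Phi\le\KL(\nu\|\mu)+\int_0^1(1-t)\Var_t\Phi\,dt\le\KL(\nu\|\mu)+\frac13\E_\mu\Psi .
\]
Let $X=\sum_Qw_Q\sum_y(\nu_Q(y)-\mu_Q(y))^2/(\nu_Q(y)+\mu_Q(y))$. The left side equals $X/2$, and $\E_\mu\Psi\le X/4$. Hence $X\le3\KL(\nu\|\mu)$. Finally, $\sum_Qw_Qh^2(\nu_Q,\mu_Q)\le X$.
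\end{proof}

We record two special cases. The queries $(\{u\},\{c\})$ with weights $s_u/(16k)$ give
\begin{equation}\label{eq:single}
\sum_us_u\,h^2(\nu_u,\mu_u)\le48k\KL(\nu\|\mu),
\end{equation}
which proves Theorem~\ref{thm:simple}. If every vertex lies in at most $N$ of the sets $S_1,S_2,\dots$, then the queries $(S_i,[k])$ with weights $1/(8Nk^2)$ show that the marginals on these sets satisfy
\begin{equation}\label{eq:crude}
\sum_ih^2(\nu_{S_i},\mu_{S_i})\le24Nk^2\KL(\nu\|\mu).
\end{equation}

\subsection{Single-vertex updates}

The next lemma is the list version of \cite[Theorem~1.3]{Miz}.

\begin{lemma}\label{lem:poincare}
In every instance, $\cE_B(f)\le k^{O(\log k)}\sum_{v\in B}\cE_v(f)$ for all $B$ and $f$.
\end{lemma}

\begin{proof}
After pinning the complement of $B$, we may assume that $B$ contains all vertices. Let
\[
E_t=\E\sum_\alpha\sum_{|T|\le t}(f(\sigma)-f(\sigma^T))^2,
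\]
so that $E_1\le2k\cE(f)$. Use \eqref{eq:treeP} with all weights zero. Sets $F$ with $|T(F)|>3k^2$ contribute at most $\frac12\Var f$ to its right side. Hence $\Var f\le6E_{3k^2}$.

Let $T$ be an $\{a,b\}$-tree with $2\le|T|\le t$, and let $v$ be a centroid of $T$, say of color $a$. Since $b\notin A_v$ and $|A_v|\ge2$, we can move $v$ to a third color. Then flip the components of $T-v$ one by one, and give $v$ the color $b$. This carries out the flip of $T$ by at most $k$ flips of trees of size at most $t/2$.

Any one of these steps, together with $v$, $a$ and $b$, determines the original flip. Indeed, while $v$ has the third color, the components of $T-v$ are the $\{a,b\}$-components adjacent to $v$, and each originally met $N(v)$ in a vertex of color $b$. Given the step, there are $O(tk)$ choices for $(v,a,b)$. So $E_t\le O(tk^2)E_{\lfloor t/2\rfloor}$, and the lemma follows by iteration.
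\end{proof}

\section{Local uniformity}\label{sec:lu}

Until the last proof of the paper, $G$ satisfies the hypotheses of Theorem~\ref{thm:main} and $k$ is sufficiently large in terms of $A$. Set
\[
\ell=\lceil(\log_2k)^A\rceil,\qquad\beta=\frac1{20000\,\ell^2},\qquad\eta=e^{-\ell^3}.
\]
The letter $K$ denotes a quantity $\exp(\ell^{O(1)})$ that may change from line to line. A ball of radius $O(\ell)$ has $e^{O(\ell^2)}$ vertices, far fewer than $1/\eta$.

An instance is \emph{derived from $G$} if its graph is an induced subgraph of $G$ and $s_u\ge k-\deg_G(u)$ for every free $u$. A free vertex is \emph{intact} if at most $k/(16\ell)$ of its neighbors in $G$ are not free. Its list then misses at most $k/(16\ell)$ colors. Counting the neighbors of $v$ by color gives the identity
\begin{equation}\label{eq:identity}
|A_v|=s_v+\sum_{c\notin L_v}n_c(v)+\sum_{c\in L_v}(n_c(v)-1)_+ .
\end{equation}

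\begin{lemma}\label{lem:lu}
In an instance derived from $G$, let $v$ be free and let all free vertices of $B_{2\ell}(v)$ be intact. Given any coloring outside $B_{2\ell}(v)$, we have $\P[|A_v|<\beta k]\le\eta^2$.
\end{lemma}

\begin{proof}
All probabilities are conditional on the outside coloring. Let $a_0=2$ and $a_{j+1}=\sqrt{ka_j}/(100\ell)$. This sequence increases to $2\beta k$, and $a_\ell\ge\beta k$. Let $\eps_j$ be the maximum of $\P[|A_x|<a_j]$ over free $x\in B_{2\ell-2j}(v)$, so that $\eps_0=0$. It suffices to prove
\begin{equation}\label{eq:rec}
\eps_{j+1}\le2^{1-a_{j+1}}+2k^2\eps_j\qquad(0\le j<\ell),
\end{equation}
since then $\eps_\ell\le k^{O(\ell)}2^{-\sqrt k/(100\ell)}\le\eta^2$.

Fix a free $x\in B_{2\ell-2j-2}(v)$. If $\deg_G(x)\le k-k/(4\ell)$, then $|A_x|\ge a_{j+1}$ always. Otherwise, by \eqref{eq:hyp},
\[
\sum_{u\in N_G(x)}\bigl(k-|N_G(u)\cap N_G(x)|\bigr)\ge\frac{3k^2}{4\ell}.
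\]
So at least $k/(2\ell)$ neighbors $u$ have at most $k-k/(4\ell)$ neighbors in common with $x$. Call them \emph{outward}.

For a free outward $u$, let $F_u$ be the set of colors of $L_u$ that appear neither on $x$ nor on $N(u)\cap N(x)$. Then $|F_u|\ge k/(6\ell)$ and $A_u\subseteq F_u$. By \eqref{eq:identity}, at most $|A_u|$ colors of $L_u$ appear more than once on $N(u)$. Hence at least half the colors of $F_u$ appear at most once on $N(u)$.

Call a neighbor of $x$ \emph{redundant} if its color lies outside $L_x$ or is shared with another neighbor of $x$. By \eqref{eq:identity} there are at most $2|A_x|$ redundant neighbors. Call $\sigma$ \emph{good} if $|A_w|\ge a_j$ for all free $w\in B_2(x)$. This fails with probability at most $k^2\eps_j$.

Let $\sigma$ be good, with $|A_x|=i$ and $i+1\le2a_{j+1}\le k/(50\ell)$. We define a switching. Choose a free outward $u$ that is not redundant; there are at least $k/(4\ell)$ choices. Choose $c\in F_u\setminus(A_x\cup\{\sigma_u\})$ that appears at most once on $N(u)$; there are at least $k/(16\ell)$ choices.
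\begin{itemize}
\item If no neighbor of $u$ has color $c$, give $u$ the color $c$. This switching has weight $1$.
\item If a neighbor $w$ has color $c$, move $w$ to any color of $A_w\setminus\{c\}$ and then give $u$ the color $c$. Each such switching has weight $1/(|A_w|-1)$.
\end{itemize}
In the second case $w\notin N(x)\cup\{x\}$. So in both cases $A_x$ gains the old color of $u$ and loses nothing. The total weight leaving $\sigma$ is at least $k^2/(64\ell^2)$.

In the new coloring $u$ is redundant and its old color lies in $A_x$. The switching is determined by $u$, its old color, and $w$ if there is one. So the total weight entering a coloring with $|A_x|=i+1$ is at most
\[
2(i+1)^2\Bigl(1+\frac k{a_j-1}\Bigr)\le\frac{6(i+1)^2k}{a_j}\le\frac12\cdot\frac{k^2}{64\ell^2}.
\]
It follows that $\P[|A_x|\le i]\le\frac12\P[|A_x|\le i+1]+k^2\eps_j$ whenever $i+1\le2a_{j+1}$. Iterating from $i=\lfloor a_{j+1}\rfloor$ gives \eqref{eq:rec}.
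\end{proof}

To pass from $h^2$ to relative entropy we need lower bounds on local probabilities.

\begin{lemma}\label{lem:lower}
In any instance, let $X$ be an independent set of at most two vertices whose lists contain $c$. Let $W\supseteq N(X)$ have at most $3k$ vertices, of which at most $R\ge1$ have color $c$ in expectation. Then $\P[\sigma^{-1}(c)\cap(W\cup X)=X]\ge k^{-O(R)}$.
\end{lemma}

\begin{proof}
With probability at least $1/2$, at most $2R$ vertices of $W$ have color $c$. They form an independent set, so we may move each of them to another available color and then give $X$ the color $c$. Each coloring has at most $k^{O(R)}$ preimages under this map.
\end{proof}

\section{Deleting and pinning vertices}\label{sec:delete}

\subsection{Construction of the deletion step}

\begin{definition}
Fix a free vertex $v$ and a linear order on its free neighbors. The \emph{certificates} of $\sigma$ at $v$ are:
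\begin{enumerate}
\item $s_v$ blank symbols, labeled with fixed distinct colors;
\item the pairs $(c,x)$, where $c\notin L_v$ and $x$ is a neighbor with color $c$;
\item the triples $(c,x,y)$, where $c\in L_v$, the neighbors $x<y$ both have color $c$, and no neighbor between them has color $c$.
\end{enumerate}
To \emph{delete} $v$, choose a uniform order and then a uniform certificate, reveal both, and remove $v$ without revealing its color. We denote the revealed information by $Y_v$.
\end{definition}

By \eqref{eq:identity} there are exactly $|A_v|$ certificates. The deletion \emph{spares} a neighbor of $v$ unless the certificate is a triple $(c,x,y)$ and that neighbor lies strictly between $x$ and $y$.

\begin{lemma}\label{lem:delete}
Given $Y_v$, the remaining coloring is uniform in the following instance: remove $v$, pin the vertices named in the certificate, and remove the color of the certificate from the lists of the neighbors that are not spared. No slack decreases, and every spared neighbor that stays free gains at least $1$.

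Given $\sigma$, each neighbor is spared with probability at least $2/3$ and is pinned with probability at most $2/|A_v|$.
\end{lemma}

\begin{proof}
A coloring of $H-v$ has probability proportional to $|A_v|$, and each of its certificates is chosen with probability $1/|A_v|$. So, given $Y_v$, all colorings of $H-v$ having the revealed certificate are equally likely. These are the colorings of the stated instance. Pinning decreases no slack, and each neighbor of $v$ loses its edge to $v$.

Now fix $\sigma$. The number of triples of color $c$ is $(n_c(v)-1)_+$ whatever the order. We may therefore choose the color and the rank of the triple before the order. A neighbor with color $c$ is always spared. Any other neighbor falls in the chosen gap with probability $1/(n_c(v)+1)\le1/3$. Finally, each neighbor is named in at most two certificates.
\end{proof}

\subsection{Analysis of the deletion step}

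Call a free vertex $v$ \emph{$s$-ready} if all free vertices of $B_{2\ell+2}(v)$ are intact and all free neighbors of $v$ have slack at least $s$.

\begin{proposition}\label{prop:cost}
In an instance derived from $G$, for $1\le s\le k$ and every $f\ge0$,
\[
\sum_{v\ s\text{-ready}}\Ent\bigl(\E[f\mid Y_v]\bigr)\le\ell^{O(1)}\,\frac ks\,\Ent f+K\cE(\sqrt f).
\]
\end{proposition}

\begin{proof}
Normalize so that $\E f=1$, and put $\nu=f\mu$. The orders are independent of $\sigma$, so we fix them. Let $\mathsf p_v$ be the kernel that sends $\sigma$ to a uniform certificate at $v$. Let $B(v)$ be the set of free vertices of $B_{2\ell+2}(v)$. All sums below run over $s$-ready $v$.

By Lemma~\ref{lem:lu}, a free vertex of $B_2(v)$ has a given color with probability at most $1/(\beta k)+\eta^2=O(\ell^2/k)$. Apply Lemma~\ref{lem:lower} with $X$ the vertices named in a certificate and $W=N(v)\cup N(X)$. It shows that each possible certificate is chosen with probability at least $k^{-O(\ell^2)}$. By \eqref{eq:std}, it therefore suffices to bound $\sum_vh^2(\nu\mathsf p_v,\mu\mathsf p_v)$.

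Let $M=\ell^4$ and $r=\ell^6$. For a certificate $y$ of $\sigma$ with color $c$, put
\[
\mathsf p'_v(\sigma,y)=\frac{\one\{n_c(v)<M\}}{|A_v|}\Bigl(1-\Bigl(1-\frac{|A_v|}k\Bigr)^r\Bigr),\qquad\mathsf p''_v=\mathsf p_v-\mathsf p'_v\ge0 .
\]
By subadditivity we may treat the two kernels separately.

\medskip
\noindent\textbf{Step 1: the main part is computed by a query.}
Draw independent uniform colors $c_0,\dots,c_r$ and ask the query $Q_v=(N(v),\{c_0,\dots,c_r\})$. Let $\tau$ be the least $i\ge1$ with $c_i\in A_v$, or $r$ if there is none. If $n_{c_0}(v)<M$, put mass $\tau$ on each certificate of color $c_0$. This defines a kernel that depends only on the answer and has row sums at most $rM$.

Given $\sigma$, we have $\E\tau=\frac k{|A_v|}(1-(1-|A_v|/k)^r)$. So the average of this kernel over $c_0,\dots,c_r$ is $\mathsf p'_v$. By \eqref{eq:dp} and subadditivity,
\[
h^2(\nu\mathsf p'_v,\mu\mathsf p'_v)\le rM\;\E_{c_0,\dots,c_r}h^2(\nu_{Q_v},\mu_{Q_v}).
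\]
Give each $v$ the total weight $s/(16(r+1)^2k)$, spread according to the law of $Q_v$. A vertex has fewer than $k$ neighbors, and a given color is drawn with probability at most $(r+1)/k$. Hence these weights are sparse, and Theorem~\ref{thm:query} gives
\[
\sum_vh^2(\nu\mathsf p'_v,\mu\mathsf p'_v)\le48\,rM(r+1)^2\,\frac ks\,\Ent f .
\]

\medskip
\noindent\textbf{Step 2: the remainder is rare.}
Condition on the colors outside $B(v)$. By Lemma~\ref{lem:lu}, except with probability $k\eta^2$, the vertex $v$ and all its free neighbors have at least $\beta k$ available colors. The vertices of an independent set are conditionally uniform on their available sets. So the probability that some $M$ neighbors share a color, while each has at least $\beta k$ available colors, is at most
\[
k\binom kM(\beta k)^{-M}\le ke^{-M}.
\]
Outside these events the row sum of $\mathsf p''_v$ is at most $e^{-\beta r}$. Hence the averaged kernel $P_{B(v)}\mathsf p''_v$ has row sums at most $\eta$. It depends only on the colors of the set $S(v)$ of free vertices in $B_{2\ell+3}(v)$.

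Let $\bar\nu=(P_{B(v)}f)\mu$. Then $\bar\nu\mathsf p''_v$ and $\mu\mathsf p''_v$ are the images of $\nu$ and $\mu$ under the averaged kernel. The triangle inequality, \eqref{eq:dp} and \eqref{eq:std} give
\[
h^2(\nu\mathsf p''_v,\mu\mathsf p''_v)\le2h^2(\nu,\bar\nu)+2h^2(\bar\nu\mathsf p''_v,\mu\mathsf p''_v)\le4\cE_{B(v)}(\sqrt f)+2\eta\,h^2(\nu_{S(v)},\mu_{S(v)}).
\]
By Lemma~\ref{lem:poincare}, the first terms sum to at most $K\cE(\sqrt f)$. By \eqref{eq:crude}, the second terms sum to at most $\eta e^{O(\ell^2)}\Ent f\le\Ent f$.
\end{proof}

\subsection{Pinning at large slack}

Call a free vertex \emph{safe} if it and all its free neighbors have slack at least $k/\ell^{11}$. A \emph{pinning round} tosses an independent coin for every vertex, with probability $e^{-\ell^4}$ of tails, and pins the safe vertices whose coins show heads.

\begin{lemma}\label{lem:pin}
In any instance, let $\xi$ consist of the coins and colors revealed by a pinning round. Then $\Ent f\le K\,\E\Ent(f\mid\xi)$ for every $f\ge0$.
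\end{lemma}

\begin{proof}
Realize the round by pinning each initially safe vertex at rate $1$ for time $\ell^4$. These vertices stay safe until they are pinned. A safe vertex has at most $\ell^{11}$ neighbors of any given color in expectation. So by Lemma~\ref{lem:lower}, each color in its list has probability at least $\exp(-\ell^{O(1)})$.

Let $\cH(t)$ be the expected conditional entropy at time $t$. By the chain rule, $-\cH'(t)$ is the expected sum of $\Ent(\E[f\mid\sigma_v])$ over the vertices still waiting to be pinned, computed in the current instance. By \eqref{eq:std} and \eqref{eq:single}, this is at most $\ell^{O(1)}\cH(t)$. Integrating proves the lemma.
\end{proof}

\section{Exceptional clusters}\label{sec:clusters}

In this section $\sigma$ is a uniform coloring of $G$. Call a vertex \emph{low} if it has fewer than $\beta k$ available colors in $G$. A random set $R\subseteq V$, defined jointly with $\sigma$, is \emph{rare} if
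\[
\P[W\subseteq R\mid\sigma]\le\eta^{|W|}
\]
for every set $W$ whose vertices have pairwise distances greater than $4$. A \emph{seed} is a vertex that is low or belongs to $R$.

\begin{lemma}\label{lem:cluster}
Let $I\subseteq V$, and let $u\ge0$ depend only on the colors outside $I$. Let $\xi$ be a random variable that determines a set $Z$ and all colors outside $Z\cup I$. Suppose that, given $\xi$, the coloring of $Z$ is uniform in an instance on $G[Z]$. Suppose also that, for some rare set $R$, every vertex of $Z$ is within distance $5\ell$ of a seed. Then
\[
\E\Ent(u^2\mid\xi)\le K\cE(u).
\]
\end{lemma}

\begin{proof}
Given $\xi$, the components of $G[Z]$ are colored independently. Let $Z_w$ be the component of $w$, and let $\Var_{Z_w}$ denote variance given $\xi$ and the colors of $Z\setminus Z_w$. A component with $z$ vertices has at most $k^z$ colorings. So tensorization of entropy and \eqref{eq:std} give
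\begin{equation}\label{eq:comp}
\E\Ent(u^2\mid\xi)\le6\ell\sum_w\E\bigl[\one\{w\in Z\}\Var_{Z_w}u\bigr].
\end{equation}

For $w\in Z$, construct points $x_1=w,x_2,\dots,x_t$ of $Z_w$ as follows. While some vertex of $Z_w$ has distance more than $20\ell$ from the chosen points, add the first vertex of $Z_w$, in a fixed order, whose distance from them is exactly $20\ell+1$. Such a vertex exists because $Z_w$ is connected. At the end, $B=B_{20\ell}(\{x_1,\dots,x_t\})$ contains $Z_w$ and is determined by $\xi$. The value of $P_{B\cup I}u$ is determined by $\xi$ and the colors of $Z\setminus Z_w$. Hence we may replace $\Var_{Z_w}u$ in \eqref{eq:comp} by $(u-P_{B\cup I}u)^2$.

The balls $D_i=B_{8\ell}(x_i)$ are disjoint and mutually nonadjacent, so the operators $P_i=P_{D_i}$ commute. They fix $P_{B\cup I}u$. Therefore $u-P_{B\cup I}u=u_1+\dots+u_t+u_*$, where
\[
u_j=P_1\cdots P_{j-1}(u-P_ju),\qquad u_*=P_1\cdots P_t(u-P_{B\cup I}u).
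\]
By Cauchy--Schwarz,
\[
(u-P_{B\cup I}u)^2\le\sum_{j\le t}2^ju_j^2+2^tu_*^2 .
\]

The function $u_j$ is determined by the set $\{x_1,\dots,x_j\}$ and the point $x_j$. Fix possible values of these. If they occur, then each ball $B_{5\ell}(x_i)$ contains a seed. Let $F_i$ be the event that this ball contains a low vertex, and put $\theta=k^{5\ell}\eta$. Since $R$ is rare, the probability given $\sigma$ that the first $j-1$ of these balls all contain seeds is at most
\[
\prod_{i<j}(\one_{F_i}+\theta).
\]
Now condition on the colors outside $D_1\cup\dots\cup D_{j-1}$. This fixes $u_j$ and makes the events $F_i$ with $i<j$ independent. Each has probability at most $\theta$ by Lemma~\ref{lem:lu}. So these values contribute at most
\[
(2\theta)^{j-1}\E u_j^2\le(2\theta)^{j-1}\cE_{D_j}(u)\le(2\theta)^{j-1}K\sum_{y\in D_j}\cE_y(u)
\]
to the expectation of the $j$th square. In the same way, a fixed value of $\{x_1,\dots,x_t\}$ contributes at most
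\[
(2\theta)^t\cE_{B\cup I}(u)\le(2\theta)^tK\sum_{y\in B}\cE_y(u)
\]
to the expectation of $u_*^2$. Here we used Lemma~\ref{lem:poincare} and the fact that $\cE_y(u)=0$ for $y\in I$.

It remains to count the occurrences of a given $\cE_y(u)$. Each set $\{x_1,\dots,x_j\}$ is connected in the $(20\ell+1)$st power of $G$, whose degrees are at most $D=k^{20\ell+1}$. At most $D(eD)^j$ such sets come within distance $20\ell$ of $y$. Each allows at most $j^2$ choices of $w$ and $x_j$. Thus the coefficient of $\cE_y(u)$ is at most
\[
K\sum_{j\ge1}2^jj^2D(eD)^j(2\theta)^{j-1}.
\]
This is $\exp(\ell^{O(1)})$, because $D\theta=e^{-\ell^3+O(\ell^2)}$.
\end{proof}

\section{Fast mixing: proof of Theorem~\ref{thm:main}}\label{sec:main}

Fix a set $I\subseteq V$ such that every vertex has at most $\beta k/2$ neighbors in $I$, and every vertex of degree at least $k/2$ has at least $\beta k/10$ neighbors in $I$. Such a set exists by Chernoff's bound and the Lov\'asz local lemma, applied to a random set of density $\beta/4$. Only vertices of $I$ will be deleted.

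For $f\ge0$ on $\Omega$, put $g=P_If$, so that $\Ent f=\Ent_If+\Ent g$. We first reduce the problem to $g$. The second estimate below is of the kind used in the martingale method of Lu and Yau \cite{LY}.

\begin{lemma}\label{lem:reduce}
We have $\Ent_If\le K\cE(\sqrt f)$ and $\cE(\sqrt g)\le K\cE(\sqrt f)$.
\end{lemma}

\begin{proof}
Pin $V\setminus I$. A vertex of $I$ that is not low now has slack at least $\beta k/2\ge k/\ell^{11}$. Run a pinning round, and let $R$ be the set of vertices whose coins show tails. This set is rare, and every vertex left free is within distance $1$ of a seed. The first estimate follows from Lemma~\ref{lem:pin} and Lemma~\ref{lem:cluster}, the latter applied with the empty set in place of $I$.

For $w\in I$ we have $\cE_w(\sqrt g)=0$. For $w\notin I$, let $f_w=P_{I\setminus N(w)}f$. Given all other colors, the colors of $w$ and of $I\setminus N(w)$ are independent. So convexity of $(x,y)\mapsto(\sqrt x-\sqrt y)^2$ gives $\cE_w(\sqrt{f_w})\le\cE_w(\sqrt f)$. Hence
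\[
\cE_w(\sqrt g)\le2\cE_w(\sqrt f)+2\E(\sqrt{f_w}-\sqrt g)^2 .
\]
Given the colors outside $I$, the function $f/g$ is a density on the colorings of $I$ whenever $g>0$. Its marginal on $I\cap N(w)$ has density $f_w/g$. By \eqref{eq:crude},
\[
\sum_{w\notin I}\E(\sqrt{f_w}-\sqrt g)^2\le24k^3\Ent_If .
\]
So the second estimate follows from the first.
\end{proof}

\begin{proposition}\label{prop:g}
If $g\ge0$ depends only on the colors outside $I$, then $\Ent g\le K\cE(\sqrt g)$.
\end{proposition}

\begin{proof}
Let $u=\sqrt g$. Let $J$ be the least integer with $2^J\ge k/\ell^{11}$, and put $p_j=2^j\ell^6/k$. Then $J\le\ell$ and $\sum_{j<J}p_j\le2\ell^{-5}$.

Starting from $G$ with full lists, run phases $j=0,\dots,J-1$, each of unit duration. During phase $j$, every free vertex of $I$ that is $2^j$-ready is deleted at rate $p_j$. After the last phase, run a pinning round. Let $\xi_t$ be everything revealed up to time $t\le J$, and let $\xi$ also include the pinning round. By Lemma~\ref{lem:delete}, the free vertices are always colored uniformly in an instance derived from $G$. The function $g$ depends only on the colors of free and pinned vertices.

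\medskip
\noindent\textbf{Step 1: the loss of entropy.}
For a free vertex $w$, the value of $P_{I\cup\{w\}}u$, computed in $G$, is determined by $\xi_t$ and the colors of the other free vertices. Hence the expectation of the form $\cE(u)$ of the current instance is at most
\[
\sum_{w\in V}\cE_{I\cup\{w\}}(u)\le K\cE(u).
\]
Both sides here refer to $G$, and the inequality follows from Lemma~\ref{lem:poincare}.

Let $\cH(t)=\E\Ent(g\mid\xi_t)$. In phase $j$, the chain rule and Proposition~\ref{prop:cost} give
\[
-\cH'(t)\le p_j\Bigl(\ell^{O(1)}\frac k{2^j}\cH(t)+K\cE(u)\Bigr)\le\ell^{O(1)}\cH(t)+K\cE(u).
\]
Integrating over $[0,J]$ and then applying Lemma~\ref{lem:pin}, we obtain
\[
\Ent g\le K\,\E\Ent(g\mid\xi)+K\cE(u).
\]
It remains to check that Lemma~\ref{lem:cluster} applies to the final set $Z$ of free vertices.

\medskip
\noindent\textbf{Step 2: a rare set.}
Put a vertex $w$ in $R$ if one of the following occurs.
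\begin{itemize}
\item[(a)] More than $\beta k/100$ of its neighbors in $G$ are deleted.
\item[(b)] More than $\beta k/100$ of its neighbors in $G$ are pinned by deletions of vertices that have at least $\beta k/2$ available colors at the time of deletion.
\item[(c$_j$)] Throughout phase $j$, the vertex $w$ is free and has at least $\beta k/20$ neighbors in $I$ that are $2^j$-ready, yet its slack grows by less than $2^j$ in that phase.
\item[(d)] Its coin in the pinning round shows tails.
\end{itemize}
Condition on $\sigma$. We bound each of (a), (b) and (c$_j$) using a counter $N_t$, whose integrated jump rate we denote by $\Lambda_t$.

In (a) and (b), let $N_t$ count the neighbors in question. Its jumps have size at most $2$, so $\exp(N_t-e^2\Lambda_t)$ is a supermartingale. In (a) the jump rate is at most $kp_j$. In (b) it is at most $k^2p_j\cdot4/(\beta k)$, by Lemma~\ref{lem:delete}. In both cases $\Lambda_J=O(k/\ell^3)$, whereas $\beta k/100=\Omega(k/\ell^2)$.

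In (c$_j$), let $N_t$ count the deletions of neighbors during phase $j$ that occur while $w$ is free and that spare it. Then $\exp(\Lambda_t/2-N_t)$ is a supermartingale. On the event (c$_j$), Lemma~\ref{lem:delete} gives $N_J<2^j$ and
\[
\Lambda_J\ge\frac23\cdot\frac{\beta k}{20}\,p_j=\Omega(2^j\ell^4).
\]

Thus each event forces a positive supermartingale that starts at $1$ to end at a value $e^{\Omega(\ell^4)}$. The counters of $w$ jump only at deletions within distance $2$ of $w$. Suppose that the vertices of $W$ have pairwise distances greater than $4$, and choose one event for each of them. The chosen supermartingales never jump simultaneously, so their product is a supermartingale. The coins are independent of the deletions. Markov's inequality and a sum over the choices of events give
\[
\P[W\subseteq R\mid\sigma]\le\bigl((J+3)e^{-\Omega(\ell^4)}\bigr)^{|W|}\le\eta^{|W|}.
\]
So $R$ is rare.

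\medskip
\noindent\textbf{Step 3: the slack grows away from the seeds.}
Pinning a neighbor of $v$ does not change $A_v$, and deleting a neighbor removes at most one color from it. So a vertex that is not a seed has at least $\beta k/2$ available colors for as long as it is free. Suppose that $B_2(w)$ contains no seed. Since (a) and (b) fail at $w$, at most $\beta k/50$ neighbors of $w$ are deleted or pinned up to time $J$. Hence $w$ is intact while it is free. If $\deg_G(w)\ge k/2$, it also keeps at least $\beta k/20$ free neighbors in $I$.

We claim that if $w$ is free at time $j$ and has no seed within distance $2\ell+5+2j$, then its slack at time $j$ is at least $2^j$. This is clear for $j=0$, and also when $\deg_G(w)<k/2$. Assume the claim for $j$. Let $w$ satisfy its hypothesis for $j+1$ and have degree at least $k/2$. All free vertices within distance $2\ell+3$ of $w$ are intact. By induction, all free vertices within distance $2$ of $w$ have slack at least $2^j$ from time $j$ on. So every free neighbor of $w$ is $2^j$-ready throughout phase $j$. Since (c$_j$) fails at $w$, its slack grows by at least $2^j$. This proves the claim.

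At time $J$, a free vertex with no seed within distance $2\ell+6+2J\le5\ell$ is therefore safe. Its coin shows heads, so it is pinned. Hence every vertex of $Z$ is within distance $5\ell$ of a seed, and Lemma~\ref{lem:cluster} gives $\E\Ent(g\mid\xi)\le K\cE(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $k$ sufficiently large in terms of $A$, Lemma~\ref{lem:reduce} and Proposition~\ref{prop:g} give the log-Sobolev inequality
\begin{equation}\label{eq:lsi}
\Ent f\le K\cE(\sqrt f)\qquad\text{for all }f\ge0,
\end{equation}
with $K=\exp((\log k)^{O(A)})$.

For bounded $k$ we use the theorem of Chen, Liu and Vigoda \cite{CLV}. It concerns spin systems of bounded degree that, under every pinning, are connected by single-site moves, have nonzero marginals bounded below, and are spectrally independent. For these it gives $\Ent f\le C'\sum_v\Ent_vf$ with $C'$ independent of $n$. Connectivity holds in every instance, and Lemma~\ref{lem:lower} bounds the marginals. Proposition~\ref{prop:tilt}, with the queries $(\{v\},[k])$ and weights $1/(8k^2)$, gives
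\[
\Var\Bigl(\sum_v\phi_v(\sigma_v)\Bigr)\le3k^2\sum_v\Var\phi_v(\sigma_v),
\]
which is spectral independence. Together with \eqref{eq:std}, this yields \eqref{eq:lsi} with a constant $K$.

Both versions of the Glauber dynamics are reversible and positive semidefinite, and their Dirichlet forms are at least $\cE/(kn)$. The standard log-Sobolev bound on the mixing time \cite{DSC} and the estimate $|\Omega|\le k^n$ now give
\[
\Tmix(\eps)=O\bigl(Kkn\,(\log(n\log k)+\log(1/\eps))\bigr)\le\exp\bigl(C(\log k)^C\bigr)\,n\log(n/\eps).\qedhere
\]
\end{proof}

\end{document}
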